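\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\hc}{\bar{\mathsf{h}}}
\newcommand{\fp}{\mathfrak{h}}
\newcommand{\ii}{\mathbf{i}}

\begin{document}
\title{The KPZ fixed point limit of non-integrable stochastic vertex models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stationary KPZ fixed point is the scaling limit of a large class of stochastic vertex models with fixed weights and arbitrary spins $I/2,J/2$. The weights are only required to preserve a product measure of a certain type and to satisfy a connectivity condition. They need not obey the Yang--Baxter equation, a duality or any monotonicity, and they may vary from vertex to vertex, periodically or at random. For $J=1$, the class contains a neighborhood of the stochastic higher spin six vertex weights in the space of all stochastic weights. The main idea is that, for an open set of weights, the influences of a vertex on the future and on the past have negatively correlated upper bounds. Analytic continuation then reaches all other weights.
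\end{abstract}
\maketitle

\section{Introduction}

\subsection{The KPZ fixed point and stochastic vertex models}
Let $\mathcal{L}$ be the directed landscape \cite{DOV22}, and let $B$ be an independent two-sided Brownian motion with variance $2|y|$ at $y$. The \emph{stationary KPZ fixed point} \cite{MQR21} is the field
\begin{equation}\label{eq:fp}
\fp(0,x)=B(x),\qquad \fp(t,x)=\sup_{y\in\mathbb{R}}\big(B(y)+\mathcal{L}(y,0;x,t)\big),\quad t>0 .
\end{equation}
The law of $\fp(1,0)$ is the Baik--Rains distribution \cite{BR00,CFS18}. The KPZ universality conjecture predicts that \eqref{eq:fp} describes the stationary fluctuations of a generic local growth model in one dimension.

Stochastic vertex models have been a testing ground for this conjecture since \cite{GS92}. When the weights are tuned with the size of the system, their height functions converge to stochastic PDEs. Borodin and Gorin \cite{BG19} obtained the stochastic telegraph equation from the stochastic six vertex model. Lin derived both this equation \cite{Lin20a} and the KPZ equation \cite{Lin20b} from the stochastic higher spin six vertex (SHS6V) model of \cite{CP16}, and asked in \cite{Lin20a} which other models share the telegraph limit. For fixed weights, one point limit laws were found in \cite{BCG16,Agg18} for the six vertex model and in \cite{IMS20} for the stationary SHS6V model. Aggarwal, Corwin and Hegde \cite{ACH24a,ACH24b} proved convergence of the six vertex model to the KPZ fixed point, and their method is expected to cover the rest of the integrable hierarchy \cite{ACS26}.

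Each of these results rests on an algebraic identity, such as the four point relation, a duality or the Yang--Baxter equation. A generic perturbation of the weights destroys the identity. Much less is known without one. A law of large numbers for periodic six vertex weights is proved in \cite{DL22}. For some non-integrable particle systems, KPZ exponents are available through couplings \cite{BKS12} or resolvent comparison \cite{QV07}. Quastel and Sarkar \cite{QS23} introduced an $L^2$ comparison with TASEP aimed at the full limit of exclusion processes, but it is unclear how to apply it to vertex models \cite{ACH24b}. We are not aware of a KPZ limit law for a vertex model with fixed weights outside the integrable families. This paper proves such a law, jointly at several points in space and time.

\subsection{Balanced vertex models}
Fix $I,J\in\ZZ_{\ge1}$ and put $n=I+J$. As in \cite{Lin20a}, a vertex absorbs $i_1$ lines from below and $j_1$ from the left, and emits $i_2$ lines upward and $j_2$ to the right. An \emph{$\LL$-matrix} is a stochastic matrix $\LL(i_1,j_1;i_2,j_2)$ on $\{0,\dots,I\}\times\{0,\dots,J\}$ that vanishes unless $i_1+j_1=i_2+j_2$. Fix numbers
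\begin{equation}\label{eq:odds}
0<a_1\le\dots\le a_I<c_1\le\dots\le c_J .
\end{equation}
A Bernoulli variable has \emph{odds} $a$ if its mean is $a/(1+a)$. Let $\mu_1$ be the law of a sum of independent Bernoulli variables with odds $a_1,\dots,a_I$. Define $\mu_2$ in the same way from $c_1,\dots,c_J$.

\begin{defin}\label{def:balanced}
An $\LL$-matrix is \emph{balanced} if it preserves $\mu_1\otimes\mu_2$. It is \emph{$\delta_0$-connected} if, for each $s$, the entries of size at least $\delta_0$ form a connected bipartite graph between the inputs and the outputs with $s$ lines. We fix $\delta_0>0$ and write $\mathcal{K}$ for the compact set of balanced $\delta_0$-connected matrices.
\end{defin}

The balanced matrices form a polytope of dimension $\sum_s(d_s-1)^2$, where $d_s$ is the number of inputs with $s$ lines. Every interior point belongs to $\mathcal K$ for some $\delta_0$.

\begin{defin}\label{def:model}
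Assign a balanced matrix $\LL_z$ to each $z\in\ZZ^2$. In a rectangle, give the incoming vertical and horizontal edges independent numbers of lines with laws $\mu_1$ and $\mu_2$. Then sample the vertices one after another, using $\LL_z$ at $z$. By balance, the edges crossing any down-right path are independent with laws $\mu_1,\mu_2$. These measures are therefore consistent, and they define the \emph{stationary model} on $\ZZ^2$.
\end{defin}

We label the faces around the vertex $(x,y)$ by $(x,y)$, $(x+1,y)$, $(x,y+1)$ and $(x+1,y+1)$. The height function $H$ vanishes at the face $(0,0)$. It drops by one across each vertical line as we move right, and rises by one across each horizontal line as we move up.

\begin{lemma}\label{lem:shs6v}
Let $q\in(0,1)$ and $\alpha<-q^{-I-J+1}$. For every $\zeta>0$, the SHS6V matrix $L^{(J)}_\alpha$ of \cite{CP16,Lin20a} lies in $\mathcal K$ for some $\delta_0$, with odds $-\zeta\alpha^{-1}q^{-i}$, $1\le i\le I$, and $\zeta q^{j-1}$, $1\le j\le J$.
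\end{lemma}

\begin{proof}
The condition on $\alpha$ is exactly the strict inequality in \eqref{eq:odds}. By the $q$-binomial theorem,
\[
\frac{\mu_1(m+1)}{\mu_1(m)}=\frac{\zeta(1-q^{m-I})}{\alpha(1-q^{m+1})}
=\zeta q^{j-1}\,\frac{L^{(1)}_{\alpha q^{j-1}}(m,1;m+1,0)}{L^{(1)}_{\alpha q^{j-1}}(m+1,0;m,1)} .
\]
So $L^{(1)}_{\alpha q^{j-1}}$ is reversible for the product of $\mu_1$ and the Bernoulli law with odds $\zeta q^{j-1}$. Fusion \cite[Lemma 1.3]{Lin20a} writes $L^{(J)}_\alpha$ as a column of these $J$ vertices, whose horizontal inputs have the Bernoulli laws conditioned on their sum. This gives balance. It also shows that all conservative weights are positive.
\end{proof}

\subsection{The influence estimate}
The limit should depend on $\mu_1,\mu_2$ but not on the weights. We explain why in the homogeneous case.

Differentiate a characteristic function $\Phi$ of the heights with respect to the weights at a single vertex $z$. The perturbation preserves both the total probability and the stationary measure. Hence the derivative is bounded by the expected product of two influences: that of $z$ on the future, and that of $z$ on the past in the time reversed model. The Cauchy--Schwarz inequality bounds the sum over $z$ by a constant, and we need it to vanish.

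Near the \emph{heat-bath} weights, for which the output depends only on the number of incoming lines, we show that $z$ can affect the future only if it nearly maximizes the current height profile plus an independent function. It can affect the past only if it nearly \emph{minimizes} the profile plus another independent function. By the Harris inequality \cite{Har60}, these two events are negatively correlated. As a result, the gradient of $\Phi$ is at most $N^{-1/3}(\log N)^{14}$ at scale $N$ (Theorem \ref{thm:influence}).

This argument needs monotone weights, and it covers only a small open set. However, $\Phi$ is a polynomial in the weights, and it is bounded by one on a complex domain that contains $\mathcal K$ and does not depend on $N$. Its limits are therefore constant on the whole domain. The domain also contains a six vertex model whose limit can be identified from \cite{ACH24b}.

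The near-maximizer property is proved with a label process. This technique comes from the microscopic concavity couplings of Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BS10,BKS12}, and related overtaking bounds appear in \cite{ACH24b}. The comparison of two dynamics in $L^2$ of a common invariant measure goes back to the sector condition \cite{Var95} and to \cite{QV07,QS23}.

\subsection{The KPZ fixed point as a scaling limit of balanced vertex models}
Let $m_k,\chi_k,\gamma_k$ be the mean, variance and third cumulant of $\mu_k$. For $w=(X,Y)$, set
\begin{equation}\label{eq:coords}
\hc(w)=m_2Y-m_1X-H(w),\qquad \xi(w)=\chi_1X-\chi_2Y,\qquad \tau(w)=\gamma_1X-\gamma_2Y .
\end{equation}
For a Bernoulli variable with mean $\rho$, the ratio of the third cumulant to the variance is $1-2\rho$. Thus \eqref{eq:odds} gives $\Delta:=\gamma_1\chi_2-\gamma_2\chi_1>0$. Let $w_N(t,x)$ be the integer part of the solution of $\xi(w)=2N^{2/3}x$, $\tau(w)=2Nt$.

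\begin{theorem}\label{thm:main}
Let $(\LL_z)_{z\in\ZZ^2}$ be independent random elements of $\mathcal K$ whose laws are periodic in $z$. For almost every realization of $(\LL_z)$, the stationary model with these weights satisfies, as $N\to\infty$,
\[
N^{-1/3}\,\hc\big(w_N(t,x)\big)\Rightarrow\fp(t,x)
\]
in finite dimensional distributions over $t\ge0$, $x\in\mathbb R$. In particular, this holds for every deterministic choice of weights in $\mathcal K$ that is constant or periodic.
\end{theorem}

\begin{cor}\label{cor:BR}
In the same setting, $(\Delta T/2)^{-1/3}\,\hc(\lfloor\chi_2T\rfloor,\lfloor\chi_1T\rfloor)$ converges to the Baik--Rains distribution as $T\to\infty$.
\end{cor}

When $J=1$, the existence of a product stationary measure is no restriction on the weights.

\begin{cor}\label{cor:J1}
Let $J=1$. Choose any turning probabilities
\[
u_m=\LL(m,1;m+1,0)\in(0,1),\qquad r_m=\LL(m+1,0;m,1)\in(0,1),\qquad 0\le m<I .
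\]
Suppose that all roots $y_1,\dots,y_I$ of $\sum_{m=0}^I y^m\prod_{k<m}(u_k/r_k)$ lie in $(-\infty,-1)$. Then, for every $\zeta>0$, Theorem \ref{thm:main} applies to the homogeneous model with odds $-\zeta/y_1,\dots,-\zeta/y_I$ and $\zeta$.
\end{cor}

The condition holds on an open subset of the $2I$-dimensional space of all weights. This subset contains the two-parameter SHS6V family of Lemma \ref{lem:shs6v}, whose roots are simple. So the KPZ limit of that model survives every small perturbation of its weights. For $I=J=1$, Theorem \ref{thm:main} covers six vertex models whose two turning probabilities vary from site to site with a fixed ratio.

\begin{remark}
If all $a_i$ exceed all $c_j$, as for the SHS6V model with $q>1$, reflect the lattice in the diagonal. The conjecture also predicts this limit for product measures not of the form \eqref{eq:odds}, provided $\Delta\neq0$, and it predicts limits for deterministic boundary data. We do not prove those statements.
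\end{remark}

Section \ref{sec:influence} constructs the couplings and proves the influence estimate. Section \ref{sec:proof} carries out the analytic continuation and identifies the limit.

\section{The influence estimate}\label{sec:influence}

We split each column into $I$ \emph{strands} with odds $a_i$, and each row into $J$ strands with odds $c_j$. A strand carries at most one line. The input or the output of a vertex is then an element $\sigma$ of $\Omega=\{0,1\}^I\times\{0,1\}^J$. Let $\pi$ be the product measure on $\Omega$ with these odds. Write $v(\sigma)$ and $h(\sigma)$ for the numbers of occupied vertical and horizontal strands, and $|\sigma|$ for their sum.

A \emph{kernel} is a complex matrix $P$ on $\Omega$ such that $P1=1$, $\pi P=\pi$, and $P(\sigma,\sigma')=0$ unless $|\sigma|=|\sigma'|$. The \emph{heat-bath kernel} $\Pi$ is the conditional expectation given $|\sigma|$. Every kernel satisfies $P\Pi=\Pi P=\Pi$. Hence, in the operator norm of $L^2(\pi)$,
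\begin{equation}\label{eq:norm}
\|P\|\le\max(1,\|P-\Pi\|).
\end{equation}
An array $(P_z)$ of stochastic kernels defines a stationary model as in Definition \ref{def:model}. The weight of a configuration in a rectangle is $\pi(\text{inputs})\prod P_z=\pi(\text{outputs})\prod P_z^*$. Rotating the lattice by $180^\circ$ therefore gives the stationary model with the adjoint kernels. The rotation reverses the order of the strands in each edge and the sign of the height. The next two lemmas do not depend on that order.

Put $\hh=-H$. A down-right path of faces crosses a sequence of strands. Its \emph{profile} is the function on the positions between these strands that agrees with $\hh$ at the faces and increases by one across each occupied strand. Sampling a vertex replaces a piece of the profile with $n$ steps by another piece with the same end values. The piece runs from the northwest face to the southeast face of the vertex.

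A \emph{rule} is a map $\Omega\to\Omega$ that preserves $|\sigma|$. It acts on such pieces and commutes with adding constants. Call a function \emph{V-shaped} if it is first nonincreasing and then nondecreasing, where either part may be empty. We call a rule \emph{regular} if, whenever it is applied to two pieces with difference $u$, the new difference $u'$ satisfies:
\begin{enumerate}
\item[(R1)] $\min u'\ge\min u$, and hence also $\max u'\le\max u$;
\item[(R2)] if $u$ is V-shaped, then so is $u'$.
\end{enumerate}
By (R1), regular rules preserve the order of profiles. By (R1) and (R2), they preserve monotonicity of $u$ on the piece. They also preserve the V-shape of the difference of two entire profiles.

We will meet two kinds of regular rules.
\begin{enumerate}
\item[(A)] Compositions of moves, each replacing one value of the profile by a nondecreasing function of itself and its two neighbors that commutes with adding constants.
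\item[(B)] Rules for which the new face height is such a function of the three old face heights, and the occupied strands of each output edge are read off from a fixed increasing chain of subsets.
\end{enumerate}
In both cases the new value of $u$ lies between the least and the greatest of the three old values. In case (B), $u'$ is moreover monotone along each output edge. Properties (R1) and (R2) follow.

\begin{lemma}\label{lem:chain}
Consider $n$ independent Bernoulli variables with odds $x_1\le\dots\le x_n$. There is a random chain $\emptyset=\mathcal C_0\subset\dots\subset\mathcal C_n=\{1,\dots,n\}$ such that every maximal chain has positive probability, and $\mathcal C_s$ has the law of the set of successes conditioned to have $s$ elements.

Suppose also that $x_I<x_{I+1}$, and let $V(s)=|\mathcal C_s\cap\{1,\dots,I\}|$. Condition on any possible values of $V(s)$ and $V(s+d)$ for which $r:=V(s+d)-V(s)$ satisfies $0<r<d$. Then
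\begin{equation}\label{eq:bias}
\PP\big(V(s+1)-V(s)=1\mid\cdot\,\big)<\frac rd,\qquad
\PP\big(V(s+d)-V(s+d-1)=0\mid\cdot\,\big)<\frac{d-r}d .
\end{equation}
\end{lemma}

\begin{proof}
Place the ranks $1,\dots,n$ on the sites $1,\dots,n$ and run the following Markov chain. Choose $k\in\{1,\dots,n-1\}$ uniformly. Of the two ranks at $k$ and $k+1$, put the smaller at $k$ with probability $p_k=x_k/(x_k+x_{k+1})\le\frac12$, and at $k+1$ otherwise. The chain is irreducible and aperiodic. Let $\mathcal C_s$ be the set of sites holding the ranks $1,\dots,s$. It evolves as an irreducible chain that is reversible for the conditioned Bernoulli law. The stationary law thus proves the first assertion.

Call the sites of $\mathcal C_{s+d}\setminus\mathcal C_s$ marked, and number them $0,\dots,d-1$ from right to left. Let $\eta$ be the number of the site holding rank $s+1$. A step at two marked sites does not change the pair $(\mathcal C_s,\mathcal C_{s+d})$, and any other step does not change $\eta$. Condition on the history of the pair and on the chosen values of $k$, and let $y_j$ be the conditional probability that $\eta\ge j$. A step at the marked sites numbered $j$ and $j-1$ replaces $y_j$ by
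\[
p_k\,y_{j-1}+(1-p_k)\,y_{j+1}
\]
and leaves the other $y_i$ unchanged. The bounds $y_j\le1-j/d$ are therefore preserved. Starting from $\eta=0$ and letting time tend to infinity, we find that $\PP(\eta\ge j\mid\mathcal C_s,\mathcal C_{s+d})\le1-j/d$ in stationarity.

The event $V(s+1)-V(s)=1$ is the event $\eta\ge d-r$, so its conditional probability is at most $r/d$. Now perform one more step. With positive conditional probability, this step has $k=I$ and both sites are marked. They are then numbered $d-r$ and $d-r-1$, and $p_I<\frac12$ makes the inequality strict. The second inequality follows by tracking rank $s+d$ and numbering from left to right.
\end{proof}

We realize $\Pi$ by the following \emph{heat-bath rule}. Sample $V$ from Lemma \ref{lem:chain} with the odds \eqref{eq:odds}. Independently, sample one chain for the $I$ vertical strands and one for the $J$ horizontal strands. On an input with $s$ lines, output the sets of sizes $V(s)$ and $s-V(s)$ from these two chains. The outputs for different $s$ are nested, so the rule is regular. Moreover, every nested pair of outputs with prescribed totals has probability at least some $p_0>0$.

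We say that a stochastic kernel is \emph{$\epsilon$-regular} if it is realized by using the heat-bath rule with probability at least $1-\epsilon$, and a random regular rule otherwise. Different vertices use independent rules, and all profiles are evolved with the same rules.

The next lemma is the main step. It says that raising a profile at one position can only be felt where the wedge grown from that position nearly reaches the actual height.

\begin{lemma}\label{lem:envelope}
There are $\epsilon_0>0$ and $\Lambda>1$, depending only on the odds, with the following property. Suppose all kernels are $\epsilon_0$-regular. Let $g,g^+$ be profiles on a finite down-right path that agree except at one interior position $i_0$, where $g^+=g+1$. Let
\[
b(i)=g^+(i_0)+\min(i-i_0,0).
\]
Evolve the three profiles up to a later down-right path with the same endpoints. Then, for every face $w$ on that path and every integer $k\ge0$,
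\[
\PP\big(g^+(w)\ne g(w),\ g(w)-b(w)\ge k\big)\le2\Lambda^{-k}.
\]
\end{lemma}

\begin{proof}
For $\theta\in(0,1)$ let $\Gamma(r,d)=(\theta^{-r}-1)/(\theta^{-d}-1)$, which tends to $r/d$ as $\theta\to1$. Choose $\theta$ and then $\epsilon_0$ so that, after adding $\epsilon_0/((1-\epsilon_0)p_0)$, the two probabilities in \eqref{eq:bias} are at most $\Gamma(r,d)$ and $\Gamma(d-r,d)$ respectively. Put $\kappa=2\theta-\theta^2<1$. Decrease $\epsilon_0$ if necessary, and choose $\Lambda\in(1,\theta^{-1}]$ with
\begin{equation}\label{eq:Lambda}
\big((1-\epsilon_0)\kappa+\epsilon_0\theta^{-2n}\big)\Lambda^n\le1 .
\end{equation}

Sample the vertices one at a time. At each stage, $D=g^+-g$ takes values in $\{0,1\}$ and $u=g-b$ is V-shaped. Let $m=\min u$, which starts at $-1$ and never decreases. The \emph{left branch} consists of the positions up to the last minimizer of $u$. The \emph{right branch} consists of those from the first minimizer on. Define
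\[
X=\max\big(\{m\}\cup\{u(f)\}\big),
\]
where $f$ ranges over the faces of the left branch for which some position $i$ of that branch has $D(i)=1$ and $u(i)\ge u(f)$. Define $Y$ in the same way from the right branch. Thus, if $f$ is a face of the left branch with $u(f)>X$, then $D=0$ at all positions of that branch with $u\ge u(f)$. Also, $D(f)=1$ at any face $f$ implies $u(f)\le\max(X,Y)$.

Call a step a \emph{bottom step} if $u$ is not monotone on the piece being updated. Let $\mathcal G$ be the filtration generated by $(g,b)$ and, at bottom steps, by whether the heat-bath rule was used. Let $Z$ start at $1$ and change only at bottom steps. There it is multiplied by $\kappa$ if the heat-bath rule is used, and by $\theta^{-2n}$ otherwise. Let $G,G'$ be independent with $\PP(G\ge j)=\PP(G'\ge j)=\theta^j$ for $j\ge0$. We claim that, at every stage,
\begin{equation}\label{eq:dom}
\EE\big[F(X-m,Y-m)\mathbf 1_{\{D\not\equiv0\}}\mid\mathcal G\big]\le Z\,\EE F(G,G')
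\end{equation}
for all bounded nondecreasing $F:\ZZ_{\ge0}^2\to[0,\infty)$.

This holds initially, because $X=Y=m$. The rule used at a step is independent of the past. So, given the updated $\mathcal G$, the rule is independent of the old $(X,Y,D)$, and the conditional law of the latter is unchanged. Write $u_-$ and $u_+$ for the values of $u$ at the left and right ends of the piece, and $u_*$ for its value at the new face. Primes denote values after the step.

\medskip
\noindent\textbf{Step 1} ($u$ is monotone on the piece). If $u$ is constant there, $X$ and $Y$ do not increase. Suppose $d=u_--u_+>0$. Then the piece lies in the left branch, $m$ is unchanged, and $Y'\le Y$. If $X<u_+$, then $D$ vanishes on the piece and $X'=X$. If $X\ge u_-$, then $X'\le X$.

It remains to consider $u_+\le X<u_-$. In this case $g^+-b=u+D\le u_-$ on the piece. By (R1) this persists after the step, so $X'<u_-$.

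Under the heat-bath rule we can say more. Let $s$ be the number of lines of $g$ at the vertex. Then $b$ has $s+d$ lines and $g^+$ has $s$ or $s+1$, so the three outputs are nested. Hence $u+D$ is nonincreasing along the new piece. Moreover, $r:=u_--u_*=V(s+d)-V(s)$, and $D\le V(s+1)-V(s)$ at the new face. If $V(s+1)=V(s)$, it follows that $D=0$ wherever $u\ge u_*$ on the piece, and so $X'\le u_+$.

Let $\mathcal E$ be the event that $u_*<u_-$ and that either the heat-bath rule is not used or $V(s+1)-V(s)=1$. We have shown that $X'\le\psi(X)$, where $\psi$ is the nondecreasing random map
\[
\psi(x)=\begin{cases}x&\text{if }x\notin[u_+,u_-),\\ u_*&\text{if }x\in[u_+,u_-)\text{ and }\mathcal E\text{ occurs},\\ u_+&\text{otherwise.}\end{cases}
\]
The outputs of $g$ and $b$ are nested under any regular rule. Given these outputs, the probability that the heat-bath rule was not used is therefore at most $\epsilon_0/((1-\epsilon_0)p_0)$. By our choice of constants,
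\[
\PP(\mathcal E\mid\mathcal G)\le\Gamma(r,d)=\frac{\theta^{u_*}-\theta^{u_-}}{\theta^{u_+}-\theta^{u_-}} ,
\]
the cases $r=0$ and $r=d$ being trivial. This says that $\psi(m+G)$ is stochastically smaller than $m+G$. Applying \eqref{eq:dom} to $F$ composed with $\psi$ in the first variable, and averaging over $\psi$, we get \eqref{eq:dom} after the step.

If $u_+>u_-$, the same argument applies to $Y$. Now $b$ has $s-d$ lines and $g^+$ has $s$ or $s-1$. We have $D\le1-(V(s)-V(s-1))$ at the new face, and we use the second inequality in \eqref{eq:bias}.

\medskip
\noindent\textbf{Step 2} (bottom steps). Suppose first that the heat-bath rule is used. The new minimum is $m'=\min(u_-,u_+)=m+e$ with $e\ge1$. If $X<m'$ and $Y<m'$, then $D$ vanishes outside the interior of the piece, so $D'\equiv0$. Otherwise assume, by symmetry, that $u_-\ge u_+$. The argument of Step 1 gives
\[
X'\le\psi(X\vee m'),\qquad Y'\le Y\vee m',
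\]
where $\psi(m'+G)$ is stochastically smaller than $m'+G$. For nondecreasing $F\ge0$, the memoryless property of $G$ and $G'$ yields
\begin{align*}
&\EE\big[F((G-e)^+,(G'-e)^+)\mathbf 1_{\{G\vee G'\ge e\}}\big]\\
&\qquad=\theta^{2e}\EE F(G,G')+\theta^e(1-\theta^e)\big(\EE F(G,0)+\EE F(0,G')\big)\le\kappa\,\EE F(G,G').
\end{align*}
The function under the first expectation is nondecreasing in $(G,G')$. Hence \eqref{eq:dom} holds with $Z'=\kappa Z$.

If another rule is used, then $u\le m+n$ on the piece before and after the step. So $X'-m'\le X-m+n$, and likewise for $Y$. Since $\EE F(G+n,G'+n)\le\theta^{-2n}\EE F(G,G')$, we obtain \eqref{eq:dom} with $Z'=\theta^{-2n}Z$. This proves the claim.

\medskip
The minimum $m$ changes only at bottom steps, and then by at most $n$. By \eqref{eq:Lambda}, $Z\Lambda^m$ is a supermartingale. Therefore \eqref{eq:dom} gives
\[
\PP\big(D(w)=1,\ u(w)\ge k\big)\le2\,\EE\big[Z\theta^{(k-m)^+}\big]\le2\,\EE\big[Z\Lambda^{m-k}\big]\le2\Lambda^{-k}.\qedhere
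\]
\end{proof}

We also need to know that a random walk plus an arbitrary function has few near-maximizers.

\begin{lemma}\label{lem:nearmax}
Let $S$ be a two-sided random walk with step law $\mu_1*\mu_2$. Let $\mathcal Y\subset\ZZ$ have at most $N^2$ elements, let $W:\mathcal Y\to\mathbb R$ be deterministic, and let $k=\lceil\log^2N\rceil+n$. For $N$ large, uniformly in $\mathcal Y$ and $W$,
\[
\sum_{j\in\mathcal Y}\PP\Big(S(j)+W(j)\ge\max_{\mathcal Y}(S+W)-k\Big)\le5\log^7N .
\]
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log^7N\rceil$ and fix $j$. Each step of $S$ is a sum of $n$ independent Bernoulli variables. Let $U$ and $U'$ be the sums of the first of these variables over the $\ell$ steps before and after $j$. They are independent binomials. Condition on all the Bernoulli variables that do not enter $U$ or $U'$, and measure $S$ from its value at $j-\ell$. Then $S(j)$ is $U$ plus a constant, while
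\[
M=\max\{S(y)+W(y):y\in\mathcal Y,\ |y-j|\ge\ell\}
\]
depends only on $U+U'$.

The map $(U,U')\mapsto(U+k+1,U'-k-1)$ sends the event $S(j)+W(j)\ge M-k$ into the event $S(j)+W(j)>M$. On the latter event, the leftmost maximizer $j_*$ of $S+W$ satisfies $|j_*-j|<\ell$. Suppose $U$ and $U'$ are within $\sqrt\ell\log N$ of their means. By the formula for the ratio of consecutive binomial probabilities, the map changes the probability of $(U,U')$ by a factor $1+O(k\ell^{-1/2}\log N)=1+o(1)$. By Hoeffding's inequality, the $j$-th term of the sum is thus at most
\[
2\,\PP(|j_*-j|<\ell)+4e^{-2\log^2N}.
\]
Summing over $j$ proves the lemma.
\end{proof}

Define the \emph{level} of a face or vertex $(x,y)$ to be $x+y$. For finitely many real numbers $\lambda_w$ with $\sum_w\lambda_w=0$, put
\begin{equation}\label{eq:Phi}
\Phi=\EE\exp\Big(\ii\sum_w\lambda_w\hh(w)\Big).
\end{equation}
We compute $\Phi$ in a rectangle containing the faces involved. It is linear in each $P_z$, so it makes sense for complex kernels as well. Write $\partial_z\Phi[Q]$ for its derivative in $P_z$ in the direction $Q$.

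\begin{theorem}\label{thm:influence}
Let $(P_z)$ be independent random kernels with periodic laws, such that all $P_z$ and $P_z^*$ are $\epsilon_0$-regular. Fix $A\ge1$. Suppose that $(\lambda_w)$ is supported in $[-AN,AN]^2$ and on at most $A$ levels, and that
\[
\max_w|\lambda_w|\le AN^{-1},\qquad\sum_w|\lambda_w|\le AN^{-1/3}.
\]
Let each $Q_z$ be a difference of two kernels, with entries bounded by $A$. Then, with $\mathbf E$ denoting the average over $(P_z)$,
\[
\mathbf E\sum_z\big|\partial_z\Phi[Q_z]\big|\le CN^{-1/3}\log^{14}N
\]
for large $N$. The constant $C$ depends only on $A$, the period and the odds.
\end{theorem}

\begin{proof}
Fix the kernels for the moment, and consider the vertices of level $t$. Index them by $j\in\ZZ$ from northwest to southeast. Let $\sigma_j,\sigma_j'$ be their inputs and outputs, and put $s_j=|\sigma_j|$. Let $S(j)$ be the height at the northwest face of vertex $j$, normalized by $S(0)=0$. These are the faces of level $t+1$. The steps $s_j=S(j+1)-S(j)$ are independent with law $\mu_1*\mu_2$.

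Call a face \emph{past} if its level is at most $t+1$, and \emph{future} otherwise. Measure all heights from the face $j=0$, and split the exponential in \eqref{eq:Phi} into a past factor and a future factor. Given $(\sigma,\sigma')$, the two factors are independent. The conditional expectation $F^+(\sigma')$ of the future factor is computed by running the model forward. The conditional expectation $F^-(\sigma)$ of the past factor is computed by running the rotated model with the adjoint kernels. Neither depends on the kernels of level $t$.

Let $z$ be the vertex $j$. Then
\[
\partial_z\Phi[Q_z]=\EE\sum_{\sigma_j,\sigma_j'}\pi(\sigma_j\mid s_j)\,Q_z(\sigma_j,\sigma_j')\,F^-(\sigma)F^+(\sigma'),
\]
where $\EE$ averages over $s_j$ and the other vertices of the level. Since $Q_z\Pi=\Pi Q_z=0$, we may subtract from $F^-$ a term that does not depend on $\sigma_j$, and from $F^+$ a term that does not depend on $\sigma'_j$. Consequently
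\begin{equation}\label{eq:osc}
\big|\partial_z\Phi[Q_z]\big|\le C\,\EE\big[\operatorname{osc}_jF^-\cdot\operatorname{osc}_jF^+\big],
\end{equation}
where $\operatorname{osc}_j$ is the oscillation over the states of vertex $j$ with $s_j$ lines.

Fix a future face $w$. Let $\mathcal Y_w$ index the faces of level $t+1$ that lie weakly to the southwest of $w$. The height at $w$ is determined by the rules above level $t$ and by the output profile between the two ends of $\mathcal Y_w$. For $y\in\mathcal Y_w$, let $\wedge_y$ be the profile that vanishes at $y$, has slope one to its left and is flat to its right. Let $W_w(y)$ be the height at $w$ grown from $\wedge_y$. The function $W_w$ is independent of $(\sigma,\sigma')$.

Any two states of vertex $j$ with $s_j$ lines are connected by at most $n^2$ changes of the kind treated in Lemma \ref{lem:envelope}. For each of these changes, the profiles $g$ and $b$ of that lemma satisfy
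\[
g\ge S(y)+\wedge_y\quad\text{for all }y\in\mathcal Y_w,\qquad b\le S(j)+n+\wedge_j .
\]
The second inequality also holds with $j+1$ in place of $j$. By monotonicity,
\[
g(w)-b(w)\ge\max_{\mathcal Y_w}(S+W_w)-S(j)-W_w(j)-n .
\]
Take $k=\lceil\log^2N\rceil$ and define
\[
q^+_{z,w}(S)=\PP\Big(S(j)+W_w(j)\ge\max_{\mathcal Y_w}(S+W_w)-k-n\;\Big|\;S\Big)
\]
if $j\in\mathcal Y_w$. Otherwise set $q^+_{z,w}=0$, as vertex $j$ then has no effect on $w$. Lemma \ref{lem:envelope} gives
\begin{equation}\label{eq:oscbound}
\operatorname{osc}_jF^+\le n^2\sum_{w\text{ future}}|\lambda_w|\big(q^+_{z,w}(S)+2\Lambda^{-k}\big).
\end{equation}

Faces of level $t+1$ do not contribute to $\operatorname{osc}_jF^-$. For faces $w$ of level at most $t$, the same argument applies in the rotated model. There the heights are $-S$, and we use the same face $j$, which the remark about $j+1$ permits. We obtain \eqref{eq:oscbound} for $F^-$, with
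\[
q^-_{z,w}(S)=\PP\Big(-S(j)+W^*_w(j)\ge\max_{\mathcal Y^*_w}(-S+W^*_w)-k-n\;\Big|\;S\Big),
\]
where the stars refer to the rotated model.

Now $q^+_{z,w}$ is nondecreasing in $s_i$ for $i<j$ and nonincreasing in $s_i$ for $i\ge j$. The function $q^-_{z,w}$ has the opposite monotonicity in every variable. The Harris inequality therefore gives
\[
\EE\big[q^-_{z,w}\,q^+_{z,w'}\big]\le\EE q^-_{z,w}\cdot\EE q^+_{z,w'} .
\]
The first factor depends only on the kernels below level $t$, and the second only on those above. Put $p^\pm(z,w)=\mathbf E\,\EE q^\pm_{z,w}$. From \eqref{eq:osc} and \eqref{eq:oscbound},
\begin{equation}\label{eq:sum}
\mathbf E\sum_z\big|\partial_z\Phi[Q_z]\big|\le C\sum_z\sum_{w,w'}|\lambda_w||\lambda_{w'}|\,p^-(z,w)\,p^+(z,w')+CN^2\Lambda^{-k}.
\end{equation}

By Lemma \ref{lem:nearmax}, applied conditionally on $W_w$ or $W_w^*$, the sum of $p^\pm(z,w)$ over all $z$ in one level is at most $5\log^7N$. The function $p^-$ is invariant when $z$ and $w$ are translated by a common period. Hence its sum over all $w$ in one level is at most $C\log^7N$. It follows that
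\[
\sum_w|\lambda_w|\,p^-(z,w)\le CN^{-1}\log^7N,\qquad
\sum_{z\text{ of level }t}\ \sum_{w'}|\lambda_{w'}|\,p^+(z,w')\le CN^{-1/3}\log^7N .
\]
Only $O(N)$ levels $t$ contribute to \eqref{eq:sum}, and the theorem follows.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We interpolate between three kinds of kernels. First, a matrix $\LL\in\mathcal K$ lifts to the kernel $\widehat\LL$ that samples the two output counts from $\LL$, and then samples the occupied strands from $\pi$ given these counts. The face heights have the same law for $\widehat\LL$ as for $\LL$.

Second, let $R$ be the kernel obtained by crossing the $I$ vertical strands with the $J$ horizontal strands as follows. Where a vertical strand with odds $a$ meets a horizontal strand with odds $c$, a lone vertical line turns right, and a lone horizontal line turns up with probability $a/c$. This is the stochastic six vertex model with $q=0$. Each crossing is reversible for $\pi$. In terms of the profile, it leaves the middle value unchanged with probability $a/c$, and otherwise sets
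\begin{equation}\label{eq:down}
\hh_{\mathrm{middle}}=\max(\hh_{\mathrm{left}},\hh_{\mathrm{right}}-1).
\end{equation}
So $R$ is realized by regular rules of type (A). The same is true of $R^*$, which is the same block with the strands in reverse order.

Third, put $\bar v=v-\Pi v$, and let $M$ be the self-adjoint operator $Mf=-\bar v\,\Pi(\bar vf)$. For $\epsilon\in\mathbb C^3$ and $\LL\in\mathcal K$, define the kernel
\[
P^\epsilon(\LL)=\Pi+\epsilon_1(R-\Pi)+\epsilon_2M+\epsilon_3(\widehat\LL-\Pi).
\]
It equals $R$ at $e_1=(1,0,0)$ and $\widehat\LL$ at $e_3=(0,0,1)$. Let
\[
\mathcal D=\Big\{\epsilon\in\mathbb C^3:\ \sup_{\LL\in\mathcal K}\|P^\epsilon(\LL)-\Pi\|<1\Big\}.
\]
This is an open convex set containing the origin.\begin{prop}\label{prop:domain}
The set $\mathcal D$ contains $e_1$ and $e_3$. It also contains a nonempty bounded open subset $\mathcal O$ of $\mathbb R^3$ on which $P^\epsilon(\LL)$ and its adjoint are $\epsilon_0$-regular for all $\LL\in\mathcal K$.
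\end{prop}

\begin{prop}\label{prop:reference}
Let all kernels equal $R$. Let $w_N^1,\dots,w_N^k$ be faces such that $\xi(w^j_N)/(2N^{2/3})\to x_j$ and $\tau(w^j_N)/(2N)\to t_j\ge0$. Then
\[
\big(N^{-1/3}\hc(w^j_N)\big)_{j\le k}\Rightarrow\big(\fp(t_j,x_j)\big)_{j\le k}.
\]
\end{prop}

We first deduce the main results from these two propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use the kernel $P^\epsilon(\LL_z)$ at $z$, and write $\EE_\epsilon$ for the resulting complex expectation. A linear combination of height differences is a linear combination of edge counts. Order the vertices of a large rectangle, and let $\boldsymbol\pi$ be the product measure on all its strands. Then \eqref{eq:Phi} takes the form
\[
\Phi=\langle1,\,U_0P_{z_1}U_1P_{z_2}\cdots U_{l-1}P_{z_l}U_l\,1\rangle_{L^2(\boldsymbol\pi)},
\]
where each $U_i$ multiplies by a function of modulus one. By \eqref{eq:norm}, every such $\Phi$ is a polynomial in $\epsilon$ with
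\begin{equation}\label{eq:bounded}
|\Phi|\le1\quad\text{on }\mathcal D .
\end{equation}

\noindent\textbf{Step 1} (a sparse sequence). Fix rational $t_j\ge0$, $x_j$ and $u_j$ for $1\le j\le k$, and set
\[
\Psi_N(\epsilon)=\EE_\epsilon\exp\Big(\ii N^{-1/3}\sum_ju_j\,\hc(w_N(t_j,x_j))\Big).
\]
Fix a rational $\delta>0$. Let $\hc_\delta(w)$ be the average of $\hc$ over $\lceil\delta N^{2/3}\rceil$ consecutive faces of the level of $w$, starting at $w$. Define $\Psi_{N,\delta}$ by replacing $\hc(w)$ with $\hc_\delta(w)-\hc_\delta(0,0)$. Along a level, $\hc$ is a centered random walk. Hence
\begin{equation}\label{eq:smear}
|\Psi_{N,\delta}-\Psi_N|\le C\sqrt\delta\quad\text{at }e_1\text{ and at }e_3 .
\end{equation}

Up to a constant factor of modulus one, $\Psi_{N,\delta}$ has the form \eqref{eq:Phi}, with coefficients as in Theorem \ref{thm:influence}. That theorem and Proposition \ref{prop:domain} give
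\[
\mathbf E\int_{\mathcal O}|\nabla\Psi_{N,\delta}(\epsilon)|\,d\epsilon\le C_\delta N^{-1/3}\log^{14}N .
\]
The right side is summable along $N_i=i^4$. So, almost surely, the integral tends to zero along this sequence, simultaneously for all rational parameters. Fix such a realization of the weights.

By \eqref{eq:bounded} and Montel's theorem, every subsequence of $\Psi_{N_i,\delta}$ has a further subsequence that converges locally uniformly on $\mathcal D$. The limit is holomorphic and its gradient vanishes on $\mathcal O$, so it is constant. Therefore $\Psi_{N_i,\delta}(e_3)-\Psi_{N_i,\delta}(e_1)\to0$. By \eqref{eq:smear} and Proposition \ref{prop:reference}, the theorem holds along $N_i$ at rational points.

\medskip
\noindent\textbf{Step 2} (all $N$ and all points). For any faces $w,w'$ and any $u\in\mathbb R$, consider
\[
\Theta(\epsilon)=1-\operatorname{Re}\,\EE_\epsilon\exp\big(\ii uN^{-1/3}(\hc(w)-\hc(w'))\big).
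\]
By \eqref{eq:bounded}, $\Theta$ is a nonnegative harmonic function on the intersection of $\mathcal D$ with the complex line through $e_1$ and $e_3$. Harnack's inequality gives $\Theta(e_3)\le C\,\Theta(e_1)$, where $C$ depends only on $\mathcal D$.

Given $N$, choose $i$ with $N_i\le N<N_{i+1}$, so that $N_i/N\to1$. Take $w=w_N(t,x)$ and $w'=w_{N_i}(t',x')$, where $(t',x')$ is rational. By Proposition \ref{prop:reference},
\[
\limsup_{N\to\infty}\Theta(e_3)\le C\Big(1-\EE\cos\big(u(\fp(t,x)-\fp(t',x'))\big)\Big).
\]
The right side tends to zero as $(t',x')\to(t,x)$. Thus we may replace each face $w_N(t_j,x_j)$ by one covered in Step 1, with an arbitrarily small change in the characteristic function. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:BR} and \ref{cor:J1}]
For the first, take $N=\Delta T/2$ and $(t,x)=(1,0)$. For the second, the stated odds give $\mu_1(m+1)/\mu_1(m)=\zeta u_m/r_m$. This is detailed balance for $\mu_1\otimes\mu_2$. The condition on the roots is \eqref{eq:odds}, and connectedness holds because all conservative weights are positive.
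\end{proof}

It remains to prove the two propositions.

\begin{proof}[Proof of Proposition \ref{prop:domain}]
Suppose $\|\widehat\LL f\|=\|f\|$. Equality in Jensen's inequality makes $f$ constant on the support of each row of $\widehat\LL$. By connectedness, $f=\Pi f$. Hence $\|\widehat\LL-\Pi\|<1$, and compactness of $\mathcal K$ gives $e_3\in\mathcal D$.

Each crossing in $R$ has the form $\Pi_{ij}-(a_i/c_j)(1-\Pi_{ij})$, where $\Pi_{ij}$ resamples the two strands given their total. So $\|Rf\|=\|f\|$ forces $\Pi_{ij}f=f$ for all $i,j$, and again $f=\Pi f$. This gives $e_1\in\mathcal D$.

Next consider the lift of any balanced $\LL$-matrix. Let $T(h,s;l)$ be the probability that at least $l$ lines exit upward, given that $s$ lines enter, $h$ of them from the left. If the three old face heights are $(0,h,s)$, the new face height is the number of lines exiting upward. Sample this number by the quantile method. The new height is then nondecreasing in the three old heights provided that, for all admissible arguments,
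\begin{equation}\label{eq:mono}
T(h+1,s;l)\ge T(h,s;l),\quad T(h,s+1;l)\ge T(h,s;l),\quad T(h-1,s-1;l-1)\ge T(h,s;l).
\end{equation}
Indeed, two ordered triples of heights are joined by a sequence of admissible triples in which one height increases by one at each step. If \eqref{eq:mono} holds, the chains of Lemma \ref{lem:chain} turn this coupling into a random rule of type (B).

Call an inequality in \eqref{eq:mono} trivial if the range of possible outputs forces both sides to be $0$, or both to be $1$. For $\Pi$, the differences in the second and third inequalities are
\[
\PP\big(V(s)=l-1,\ V(s+1)=l\big)\quad\text{and}\quad\PP\big(V(s-1)=V(s)=l-1\big).
\]
By Lemma \ref{lem:chain}, these are positive in all nontrivial cases. The first inequality is an equality for $\Pi$. Now $\Pi+\delta M$ is the lift of a balanced $\LL$-matrix when $\delta>0$ is small. For this matrix, the difference in the first inequality is $\delta\,\pi[\bar v\,\mathbf 1_{\{v\ge l\}}\mid s]$, which is positive in all nontrivial cases.

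Fix a small $\delta$ for which all nontrivial inequalities are strict. Then there is $\delta'>0$ such that, for all $|\epsilon'|<\delta'$ and $\LL\in\mathcal K$, the kernel
\[
P'=\Pi+\delta M+\epsilon'(\widehat\LL-\Pi)
\]
and its adjoint are stochastic and satisfy \eqref{eq:mono}. With $\epsilon'=\delta\epsilon_3/\epsilon_2$, we have
\[
P^\epsilon(\LL)=(1-\epsilon_1-\epsilon_2/\delta)\,\Pi+\epsilon_1R+(\epsilon_2/\delta)\,P'.
\]
So we may take for $\mathcal O$ the set of real $\epsilon\in\mathcal D$ with $\epsilon_1,\epsilon_2>0$, $\epsilon_1+\epsilon_2/\delta<\epsilon_0$ and $\delta|\epsilon_3|<\delta'\epsilon_2$.
\end{proof}

For Proposition \ref{prop:reference} we work on the lattice of strands, and we allow the odds to be arranged in any order. The definitions \eqref{eq:coords} extend to this setting. Each column strand between the origin and $w$ adds its mean, variance and third cumulant to $\EE\hh(w)$, $\xi(w)$ and $\tau(w)$ respectively, and each row strand subtracts them. The signs are reversed on the negative side of the origin. We put $\hc=\hh-\EE\hh$, and we call the level lines of $\xi$ \emph{characteristics}.

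The only asymptotic input is the homogeneous case. It is the main theorem of \cite{ACH24b} with $q=0$ and $b^{\to}=1-a/c$, which reads as follows in our coordinates.

\begin{theorem}[\cite{ACH24b}]\label{thm:ACH}
Let all columns have odds $a$ and all rows have odds $c>a$, and center heights by their stationary mean. Start from deterministic profiles on the vertical axis. Let $f_N(x)$ be $N^{-1/3}$ times the centered height at $\xi=2N^{2/3}x$. Suppose $f_N(x)\le C(1+|x|)$, and that $f_N$ converges to an upper semicontinuous $f\not\equiv-\infty$ in the local hypograph topology. Fix $t>0$, and take the vertical line through the point $\xi=0$, $\tau=2Nt$. Then $N^{-1/3}$ times the centered height on this line at $\xi=2N^{2/3}x$ converges, in finite dimensional distributions over $x$, to
\[
\sup_y\big(f(y)+\mathcal L(y,0;x,t)\big).
\]
The convergence is joint for finitely many initial profiles evolved with the same rules.
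\end{theorem}

By Donsker's theorem and Skorokhod representation, this also applies to stationary initial data, with $f=B$. In particular, in the homogeneous stationary model, the increment of $\hc$ along a piece of characteristic of length $T$ is tight after division by $1+T^{1/3}$.

\begin{proof}[Proof of Proposition \ref{prop:reference}]
We reduce to a bounded number of homogeneous blocks and apply Theorem \ref{thm:ACH} in each.

\medskip
\noindent\textbf{Step 1} (sorting the strands). Let $D_i$ be the move \eqref{eq:down} at position $i$, and put $\check R_i(u)=u+(1-u)D_i$. A crossing is $\check R_i(a/c)$. The relations $D_i^2=D_i$ and $D_iD_{i+1}D_i=D_{i+1}D_iD_{i+1}$ imply the Yang--Baxter equation
\[
\check R_i(u)\check R_{i+1}(uu')\check R_i(u')=\check R_{i+1}(u')\check R_i(uu')\check R_{i+1}(u).
\]
For two adjacent columns with odds $a\ge a'$, the crossing $\check R(a'/a)$ is stochastic. It carries the product measure with odds $(a,a')$ to the one with odds $(a',a)$. Insert it below a large rectangle and pull it through all the rows, as in \cite{BP18}. This shows that exchanging the two columns preserves the joint law of the heights at all faces not between them. The same holds for rows.

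The coordinates of the origin and of $w^1_N,\dots,w^k_N$ cut the columns and the rows into boundedly many groups. Sort the strands within each bounded group, and make the odds constant in the unbounded ones, which play no role. This changes neither the joint law of the $\hc(w_N^j)$ nor the values of $\xi$ and $\tau$ at these faces. We may therefore assume that the odds are piecewise constant, with a bounded number of interfaces.

\medskip
\noindent\textbf{Step 2} (continuity). Extend $\xi$ and $\tau$ piecewise linearly to the plane. The characteristics are increasing broken lines. By \eqref{eq:odds}, $\tau$ increases along them at a rate bounded above and below. So $(\xi,\tau)$ are global coordinates. Let $\fp_N(t,x)$ be $N^{-1/3}\hc$ at the face nearest to the point $\xi=2N^{2/3}x$, $\tau=2Nt$.

Consider two faces whose $\xi$-coordinates differ by at most $\delta N^{2/3}$ and whose $\tau$-coordinates differ by at most $\delta N$. Join them by a vertical segment of length $O(\delta N^{2/3})$ and a piece of characteristic of length $O(\delta N)$. The increment of $\hc$ along the segment has variance $O(\delta N^{2/3})$. The characteristic splits into boundedly many pieces inside homogeneous blocks, where the tightness noted above applies. Hence the difference of $N^{-1/3}\hc$ at the two faces tends to zero in probability as $N\to\infty$ and then $\delta\to0$, uniformly in the faces.

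Pass to a subsequence along which the interface positions divided by $N$ converge, and $\fp_N$ converges in finite dimensional distributions to a field $\tilde\fp$. This field is continuous in probability, and $\tilde\fp(0,0)=0$. For each $t$, the increments of $\tilde\fp(t,\cdot)$ are those of a Brownian motion with the same variance as $B$, because $\hc$ has independent increments along vertical lines. It suffices to identify $\tilde\fp$ with $\fp$.

\medskip
\noindent\textbf{Step 3} (transition probabilities). The limit of the characteristic through the origin meets the limiting interfaces at finitely many times. Let $0<s<t$ be such that $[s,t]$ contains none of them. By Step 2, we may read the field at times $s$ and $t$ on the vertical lines through the corresponding points of this characteristic.

Fix $K>0$, and consider the window $|\xi|\le2KN^{2/3}$ on the first line. Keep the profile in the window, fill all strands above it, and empty all strands below it. Let $\fp_N^K(t,\cdot)$ be the rescaled height grown from this profile with the same rules. Given $x$ and large $N$, the value $\fp_N^K(t,x)$ depends only on the window and on the rules in the rectangle between the bottom of the window and the target face. This rectangle lies in a single homogeneous block. Up to a common height shift, the pair $(\fp_N(t,x),\fp^K_N(t,x))$ thus has the same law as in the homogeneous stationary model. By Theorem \ref{thm:ACH}, the difference of the pair converges in law to
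\[
\sup_y\big(B(y)+\mathcal L(y,0;x,t-s)\big)-\sup_{|y|\le K}\big(B(y)+\mathcal L(y,0;x,t-s)\big).
\]
This tends to zero in probability as $K\to\infty$.

The rules in the rectangle are independent of everything to the left of the first line. The rescaled profile in the window is tight in $C[-K,K]$. Apply Theorem \ref{thm:ACH} conditionally on this profile, and then let $K\to\infty$. We find that, given $(\tilde\fp(r,\cdot))_{r\le s}$, the field $\tilde\fp(t,\cdot)$ has the finite dimensional distributions of
\begin{equation}\label{eq:transition}
x\mapsto\sup_y\big(\tilde\fp(s,y)+\mathcal L(y,s;x,t)\big),
\end{equation}
with $\mathcal L$ independent of the past.

Finally, $\tilde\fp(s,\cdot)$ has Brownian increments for every $s$, so it is continuous in probability in $s$ for the locally uniform topology. By the continuity and parabolic decay of $\mathcal L$ \cite{DOV22}, \eqref{eq:transition} is continuous in probability in $(s,t)$. The conclusion therefore extends to intervals whose endpoints are interface times or $0$. The metric composition law of $\mathcal L$ extends it to all $0\le s<t$. Hence $\tilde\fp$ has the law \eqref{eq:fp}.
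\end{proof}

\end{document}
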